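\documentclass[twoside, centertags]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lk}{Lk}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\hq}{/\!\!/}

\begin{document}

\title[Topological $4$-manifold bundles and homological stability]{Topological $4$-manifold bundles \\ and homological stability}
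\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the classifying spaces of the homeomorphism groups of compact simply connected $4$-manifolds satisfy homological stability with respect to connected sum with $S^2\times S^2$, in the same range as in higher dimensions. The theorem extends to virtually polycyclic fundamental groups. The corresponding statement for diffeomorphism groups is known to be false. We deduce that, in the stable range, the homology of the classifying space of the homeomorphism group of a closed simply connected $4$-manifold, relative to a disc, depends only on the parity of the intersection form. The proof is an induction over open subsets of the manifold. Casson's finger moves keep their fundamental groups under control, and Freedman's theorem is used to find one connected summand at a time.
\end{abstract}

\maketitle

\section{Introduction}

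In \cite{RS}, Raptis and Steimle showed that the characteristic classes which enter the Dwyer--Weiss--Williams index theorem \cite{DWW} for bundles of compact topological manifolds are already defined on the topological cobordism category of \cite{GLK}. Classes which come from a cobordism category are \emph{stable}: in positive degrees, they do not notice the fiberwise connected sum with a fixed manifold. How much such classes can say about bundles with a given fiber $M^{2n}$ therefore depends on \emph{homological stability}. This is the assertion that the homology of $B\Homeo_\partial(M)$ is unchanged by connected sum with $S^n\times S^n$, in a range which grows with the number of such summands in $M$. For surfaces it is Harer's theorem \cite{Ha}. For simply connected manifolds of dimension $2n\geq 6$ it is due to Galatius and Randal-Williams \cite{GRW1} in the smooth category and to Kupers \cite{Ku} in the topological category, and Friedrich \cite{Fr} extended the smooth theorem to virtually polycyclic fundamental groups. In dimension four, Konno and Lin \cite{KL} proved that the smooth statement fails in every positive degree. The topological statement has remained open (see the survey \cite{Ko}); its counterpart in degree zero is the cancellation theorem of Hambleton--Kreck \cite{HK} and Crowley--Sixt \cite{CS}.

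In this paper we settle the case of dimension four. Let $M$ be a compact simply connected topological $4$-manifold with non-empty boundary, whose intersection form contains $g$ orthogonal hyperbolic planes. We prove that
\[
H_k\big(B\Homeo_\partial(M)\big)\longrightarrow H_k\big(B\Homeo_\partial(M\#(S^2\times S^2))\big)
\]
is an isomorphism for $2k\leq g-3$ and an epimorphism for $2k\leq g-1$ (Theorem \ref{main_thm}). This is exactly the range of \cite{GRW1}. The same theorem covers all virtually polycyclic fundamental groups, with the range shifted by a constant, and also connected sum with $\CP^2$ for positive definite manifolds.

Theorem \ref{other_summands} treats other simply connected summands. It implies a parametrized companion of Freedman's classification: for a closed simply connected $4$-manifold $Y$ and $2k\leq \min(b^+(Y),b^-(Y))-4$, the group $H_k(B\Homeo(Y,D^4))$ depends only on the parity of the intersection form (Corollary \ref{parity}). In the same range the Miller--Morita--Mumford classes are algebraically independent. If $Y$ is smooth, then every topologically invariant characteristic class of smooth $(Y,D^4)$-bundles in this range comes from the cobordism category (Corollary \ref{char_classes}).

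As usual, stability follows from the high connectivity of a complex of disjoint connected summands. In \cite{GRW1, Ku} this is proved by lifting null-homotopies from an algebraic complex with the Whitney trick. The lifting takes place in the complement of arbitrarily many intersecting spheres. In dimension four there is no control over the fundamental group of this complement, so Freedman's theorem does not apply to it. We do not lift null-homotopies. Instead we prove, by induction, a connectivity theorem for all suitable open subsets of $M$ at once (Theorem \ref{connectivity}). A nerve argument, modeled on that of Mirzaii and van der Kallen \cite{MvdK}, reduces the inductive step to the complement of a single simplex and one further summand. Finger moves \cite{Ca} of the latter give all these complements the right fundamental group (Proposition \ref{finger}). The definition of the complexes, their algebraic analogues, and the passage from connectivity to stability are taken from \cite{GRW1, Ku, Fr}. We do not compute the stable homology here. One case that our method does not reach is recorded as Conjecture \ref{conjecture}.

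\section{Complexes of Connected Summands}

\subsection{Preliminaries}
Manifolds are topological and submanifolds are locally flat. We use freely Quinn's results on normal bundles, transversality, and connected sums in dimension four; see \cite[Chapters 8 and 9]{FQ} and \cite{FNOP}. A space is $(-1)$-connected if it is non-empty, and every space is $k$-connected for $k\leq -2$.

In this section $M$ is a connected $4$-manifold, not necessarily compact or orientable, with a boundary chart $\chi\colon \RR^4_+=\RR^3\times[0,\infty)\to M$. The interval $J=\{\chi(te_1) : 0<t<1\}\subset\partial M$ serves as a base point, the chart gives a local orientation, and we write $\pi=\pi_1(M)$.

Let $X$ be $S^2\times S^2$ or $\CP^2$, and let $H=\RR^4_+\# X$, where the sum is formed away from the unit half-ball. The \emph{core} $C\subset H$ consists of the two spheres $S^2\vee S^2$, respectively the sphere $\CP^1$, together with an arc joining them to $0\in\partial H$. We choose it so that $H$ is an open regular neighborhood of $C$. In particular $H\setminus C\cong D^3\times(0,\infty)$.

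\begin{definition}
A \emph{summand} of $M$ is a triple $(t,\epsilon,\phi)$, where $t,\epsilon\in(0,1)$ and $\phi\colon H\to M$ is an open embedding such that $\phi(x)=\chi(x+te_1)$ for $|x|\leq\epsilon$. We denote it simply by $\phi$. Its \emph{core} is $C_\phi=\phi(C)$ and its \emph{foot} is $\phi(0)\in J$. Its \emph{class} is the pair of elements, respectively the element, of $\pi_2(M)$ given by its spheres and its arc.

The simplicial complex $K(M)$ has the summands as vertices, and a finite set $\sigma$ of summands is a simplex if their cores are pairwise disjoint. We write $C_\sigma$ for the union of these cores.
\end{definition}

Let $\lambda$ denote the $\ZZ\pi$-valued intersection form on $\pi_2(M)$. We consider two settings, in both of which $M$ is compact.
\begin{itemize}
\item[(H)] $X=S^2\times S^2$ and $\pi$ is virtually polycyclic. Let $Q(M)\subset \pi_2(M)$ be the kernel of $w_2$. Its elements are represented by immersions with trivial normal bundle, and Wall's self-intersection number $\mu$ of these makes $Q(M)$ a quadratic module over $\ZZ\pi$, with the $w_1$-twisted involution. An \emph{algebraic summand} is a pair $(e,f)$ in $Q(M)$ with $\mu(e)=\mu(f)=0$ and $\lambda(e,f)=1$. For a submodule $U\subset Q(M)$, let $g(U)$ be the largest number of pairwise orthogonal algebraic summands in $U$, and let
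\[ r(U)=\sup\nolimits_n\big(g(U\oplus\HH^n)-n\big)\geq g(U),\]
where $\HH$ is the hyperbolic plane. This is finite, since $2r(U)\leq \dim H_2(M;\ZZ/2)$.
\item[(D)] $X=\CP^2$, and $M$ is simply connected with positive definite intersection form. Let $Q(M)=H_2(M)$. An \emph{algebraic summand} is an element $x$ with $\lambda(x,x)=1$. Any two of these are orthogonal or agree up to sign. Let $r(U)$ be the number of pairs $\pm x$ of algebraic summands in $U$.
\end{itemize}
In both settings we put $r(M)=r(Q(M))$. An algebraic summand $v$ in $U$ splits off orthogonally, so that
\begin{equation}\label{rank}
r(U\cap v^\perp)=r(U)-1 \qquad\text{and}\qquad r(M\# X)=r(M)+1 .
\end{equation}
Let $A(U)$ be the simplicial complex of sets of pairwise orthogonal algebraic summands in $U$.

\begin{theorem}[Galatius--Randal-Williams, Friedrich]\label{algebra}
There is an integer $c\geq 4$, depending only on $\pi$ and $w_1$, such that $A(U)$ is $k$-connected whenever $r(U)\geq 2k+c$. If $\pi$ is trivial, one may take $c=4$.
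\end{theorem}
\begin{proof}
In setting (D) the complex is a sphere of dimension $r(U)-1$. In setting (H) with trivial $\pi$, this is \cite[Theorem 3.2]{GRW1}. In general $\ZZ\pi$ has finite unitary stable rank $\mathrm{usr}(\ZZ\pi)$ \cite[Theorem 7.3]{CS}. By \cite[Theorem 3.4]{Fr}, for any quadratic module $V$ the link of $n$ orthogonal algebraic summands in $A(V)$ is $\lfloor (g(V)-n-\mathrm{usr}(\ZZ\pi)-3)/2\rfloor$-connected. (It is stated there for the poset of ordered simplices, of which the complex is a homotopy retract.) Apply this to $\HH^n\subset U\oplus\HH^n$.
\end{proof}

We fix such a constant $c$ from now on.

\begin{definition}
An open subset $O\subset M$ is \emph{admissible} if it is connected, it meets $J$, and $\pi_1(O)\to\pi_1(M)$ is an isomorphism. It \emph{carries} a subset of $\pi_2(M)$ if this subset lies in the image of $\pi_2(O)$.
\end{definition}

The following is the only step in the proof of Theorem \ref{main_thm} which has no smooth analogue.

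\begin{theorem}[Freedman, Freedman--Quinn]\label{freedman}
Let $O\subset M$ be admissible.
\begin{itemize}
\item[(i)] In setting \textup{(H)}, every algebraic summand carried by $O$ is the class of a summand with core in $O$.
\item[(ii)] Let $X=\CP^2$ and let $\pi$ be trivial. Suppose that $O$ carries classes $x$ and $y$ such that $\lambda(x,x)=\lambda(x,y)=1$ and $\lambda(y,y)$ is even. Then $x$ is the class of a summand with core in $O$.
\end{itemize}
\end{theorem}
\begin{proof}
Lift the given classes to $\pi_2(O)$. Since $O$ is admissible, the lifts have the same intersection and self-intersection numbers. Virtually polycyclic groups are good in the sense of \cite{FQ}. In a connected $4$-manifold with good fundamental group, a hyperbolic pair is represented by the two factors of a connected summand $S^2\times S^2$; see \cite[Theorem 10.3(1)]{FQ} or \cite[Corollary 1.4]{PRT}. In case (ii), the class $y$ is represented by an immersed sphere with trivial normal bundle which is algebraically dual to $x$. So $x$ is represented by an embedded sphere, by the sphere embedding theorem \cite[Section 10.5]{FQ}, \cite{PRT}, and its normal bundle has Euler number $1$.

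In both cases we obtain a copy of $X\setminus\mathring D^4$ in $O$ and a base path to a point of $O\cap J$. Make this path an embedded arc outside the copy. A neighborhood of the union is the required copy of $H$. The orientations match because the intersection number along the base path is $+1$.
\end{proof}

In setting (D), part (ii) applies to every algebraic summand $x$ in a submodule $U$ with $r(U)\geq2$ which is carried by $O$: take $y=x+x'$, where $x'\in U$ is an algebraic summand orthogonal to $x$.

We will also need the following standard facts about simplicial complexes.

\begin{lemma}\label{carrier}
Let $Z$ and $L$ be simplicial complexes. For each simplex $\sigma$ of $Z$, let $L_\sigma\subset L$ be a $(k-\dim\sigma-1)$-connected subcomplex, such that $L_\sigma\supset L_\tau$ whenever $\sigma\subset\tau$.
\begin{itemize}
\item[(i)] The projection $T=\bigcup_\sigma \sigma\times L_\sigma\to Z$ is $k$-connected.
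\item[(ii)] Suppose that $Z\subset L$ and $\dim Z\leq k$, and that there is a vertex $\phi$ of $L$ with $L_\sigma\subset\Lk_L(\sigma)\cap\Lk_L(\phi)$ for all $\sigma$. Then $Z\to L$ is null-homotopic.
\end{itemize}
\end{lemma}
\begin{proof}
After ordering the vertices of $Z$, the projection is the realization of a map of semi-simplicial spaces which is $(k-p)$-connected in degree $p$. Such a realization is $k$-connected \cite[Proposition 2.7]{GRW1}. In (ii), the projection therefore has a section up to homotopy. The two projections $T\to L$ are homotopic along straight lines in the joins $\sigma * L_\sigma$, and the second one lands in the star of $\phi$.
\end{proof}

\subsection{Finger moves}
A finite set of summands is in \emph{general position} if different cores meet only in transverse double points between spheres. In particular, these points lie on no arc and on no third sphere.

\begin{lemma}\label{general_position}
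Let $\psi_1,\dots,\psi_n$ be in general position, let $\phi$ be a summand, and let $V$ be a neighborhood of $C_\phi$. Then there is a summand $\phi'$, with the same class as $\phi$ and with core in $V$, such that $\psi_1,\dots,\psi_n,\phi'$ are in general position.
\end{lemma}
\begin{proof}
We compose $\phi$ with small ambient isotopies, decreasing $\epsilon$ when necessary. An isotopy which is a translation near the foot moves the foot off the other cores. The remaining isotopies are supported in the interior of $M$ and are supplied by transversality \cite[Section 9.5]{FQ}. First make $C_\phi$ disjoint from the arcs and double points of $\bigcup C_{\psi_i}$, and make the arc and double point of $C_\phi$ disjoint from $\bigcup C_{\psi_i}$. These conditions are open, so they can be achieved one after the other. The intersections of the various pairs of spheres are now disjoint compact sets, and we make the spheres transverse near each of them separately.
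\end{proof}

Let $O$ be admissible, and let $D\subset O$ be the union of the cores of finitely many summands in general position, with $m$ spheres altogether. A tilde denotes the preimage in the universal cover of $M$. By transversality, $O\setminus D$ is connected and $\pi_1(O\setminus D)\to\pi$ is surjective. Its kernel
\[ \Gamma(D)=\pi_1(\widetilde O\setminus\widetilde D)\]
is normally generated by the meridians of the $m$ spheres. The space $\widetilde D$ is obtained from disjoint spheres by identifying points and attaching arcs. So duality gives
\[H_2(\widetilde O,\widetilde O\setminus\widetilde D)\cong H^2_c(\widetilde D,\widetilde D\cap\partial\widetilde O)\cong(\ZZ\pi)^m,\]
and we have an exact sequence
\begin{equation}\label{sequence}
H_2(\widetilde O\setminus\widetilde D)\longrightarrow \pi_2(O)\xrightarrow{\ \lambda_D\ }(\ZZ\pi)^m\longrightarrow \Gamma(D)^{\mathrm{ab}}\longrightarrow 0,
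\end{equation}
where $\lambda_D$ records the intersection numbers with the spheres of $D$.

\begin{lemma}\label{complement}
If $\Gamma(D)$ is trivial, then $O\setminus D$ is admissible, and it carries every class which is carried by $O$ and orthogonal to the spheres of $D$. This is the case when $D=C_\sigma$ for a simplex $\sigma$.
\end{lemma}
\begin{proof}
The set $O\cap J$ is infinite and contains only finitely many points of $D$. So the first claim follows from \eqref{sequence} and the Hurewicz theorem. For the second, each core has arbitrarily small neighborhoods in which its complement is $D^3\times(0,\infty)$. Hence all meridians are null-homotopic in $O\setminus C_\sigma$.
\end{proof}

The next proposition is a variant of Casson's procedure for simplifying the complement of an immersed surface \cite[Lecture I]{Ca}. What matters for us is that only one summand moves, that it stays embedded, and that many complements can be treated simultaneously.

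\begin{proposition}\label{finger}
Let $O$ be admissible, let $Z\subset K(M)$ be a finite subcomplex, and let $\phi$ be a summand. Suppose that $\phi$ and the vertices of $Z$ are in general position and have cores in $O$. Suppose also that $\lambda_{C_\phi\cup C_\sigma}$ is surjective for every simplex $\sigma$ of $Z$. Then $\phi$ can be changed by an ambient isotopy with compact support in the interior of $O$, so that these hypotheses still hold and $\Gamma(C_\phi\cup C_\sigma)$ is trivial for every $\sigma$.
\end{proposition}
\begin{proof}
Let $S$ be a sphere of $\phi$ and let $S'$ be a sphere of a vertex $\psi$ of $Z$. Let $\gamma$ be an arc in $O$ from $S$ to $S'$ which is otherwise disjoint from all the cores. The finger move along $\gamma$ pushes $S$ along $\gamma$ and through $S'$, creating two new double points. This changes $\phi$ by an ambient isotopy and preserves the hypotheses. If $\psi\notin\sigma$, the move does not change $\pi_1(O\setminus(C_\phi\cup C_\sigma))$. If $\psi\in\sigma$, then by Casson's lemma \cite[Lecture I]{Ca} it replaces this group with its quotient by one relation: the meridians of $S$ and $S'$, joined along $\gamma$, commute. In particular, if $\Gamma(C_\phi\cup C_\sigma)$ is trivial, then it stays trivial. So it suffices to treat one simplex $\sigma$ at a time.

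Write $G=\pi_1(O\setminus(C_\phi\cup C_\sigma))$ and $\Gamma=\Gamma(C_\phi\cup C_\sigma)$. Let $\mathcal A$ and $\mathcal B$ be the sets of all conjugates in $G$ of the meridians of $C_\phi$ and of $C_\sigma$, respectively. The quotients of $G$ by $\mathcal A$ and by $\mathcal B$ are $\pi_1(O\setminus C_\sigma)$ and $\pi_1(O\setminus C_\phi)$. Both are equal to $\pi$ by Lemma \ref{complement}. Thus \emph{each} of the sets $\mathcal A$ and $\mathcal B$ generates $\Gamma$. It follows that the commutators $[a,b]$, with $a\in\mathcal A$ and $b\in\mathcal B$, generate $[\Gamma,\Gamma]$.

On the other hand, $[\Gamma,\Gamma]=\Gamma$ by \eqref{sequence} and the surjectivity hypothesis. Since $\Gamma$ is normally generated in $G$ by finitely many elements, it is normally generated by finitely many of the commutators $[a,b]$. Each of these is, up to conjugation, the relation associated with a path from a sphere of $\phi$ to a sphere of $\sigma$. By transversality we may take these paths to be disjoint arcs which meet the cores of $\phi$ and of the vertices of $Z$ only at their endpoints. The finger moves along these arcs kill $\Gamma$.
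\end{proof}

\subsection{A connectivity theorem}
For an open subset $O\subset M$ and a submodule $U\subset Q(M)$, let $K(O,U)\subset K(M)$ be the full subcomplex on the summands with core in $O$ and class in $U$. For a set $\sigma$ of summands or of algebraic summands, let $\sigma^\perp$ denote the orthogonal complement of their classes.

\begin{theorem}\label{connectivity}
In setting \textup{(H)} or \textup{(D)}, let $O\subset M$ be admissible and let $U\subset Q(M)$ be a submodule carried by $O$. If $r(U)\geq 2k+c$, then $K(O,U)$ is $k$-connected.
\end{theorem}
\begin{proof}
We argue by induction on $k$, for all pairs $(O,U)$ at once. For $k=-1$ we have $r(U)\geq2$, the complex $A(U)$ has a vertex by Theorem \ref{algebra}, and Theorem \ref{freedman} applies. Now let $k\geq 0$ and write $L=K(O,U)$. We will use \eqref{rank} without further comment.

\emph{Step 1. Let $Z\subset L$ be a finite subcomplex of dimension at most $k$. Then its inclusion is homotopic to a simplicial embedding which preserves the classes of the vertices and puts them in general position.}

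We move the vertices one at a time. Let $\psi$ be the next vertex. Its link in $L$ is $K(O\setminus C_\psi,U\cap\psi^\perp)$, which is $(k-1)$-connected by Lemma \ref{complement} and the inductive hypothesis. Since $\Lk_Z(\psi)$ has dimension at most $k-1$, its inclusion extends to a map $h$ from its cone to a finite subcomplex $F\subset\Lk_L(\psi)$. By Lemma \ref{general_position}, there is a new vertex $\psi'$ of $L$, with the same class as $\psi$, which is in general position with the vertices already treated and whose core misses the cores of the vertices of $F$. The cones $\psi*F$ and $\psi'*F$ are contractible. So the inclusions of $\psi*\Lk_Z(\psi)$ and of $\psi'*\Lk_Z(\psi)$ are both homotopic to $h$ relative to $\Lk_Z(\psi)$, and we may replace $\psi$ by $\psi'$.

\emph{Step 2. Let $v$ be a vertex of $A(U)$. Then every finite subcomplex $Z$ of $K(O,U\cap v^\perp)$ of dimension at most $k$ is null-homotopic in $L$.}

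By Step 1 we may assume that the vertices of $Z$ are in general position. By Theorem \ref{freedman} and Lemma \ref{general_position}, there is a vertex $\phi$ of $L$ with class $v$ which is in general position with them. For each simplex $\sigma$ of $Z$, the class of $\phi$ is orthogonal to $\sigma$. Hence the spheres of $C_\phi\cup C_\sigma$ have an invertible intersection matrix, and $\lambda_{C_\phi\cup C_\sigma}$ is surjective. By Proposition \ref{finger} and Lemma \ref{complement}, we can choose $\phi$ so that each
\[O_\sigma=O\setminus(C_\phi\cup C_\sigma)\]
is admissible and carries $U_\sigma=U\cap v^\perp\cap\sigma^\perp$. If $\dim\sigma=p$, then
\[r(U_\sigma)\geq 2k+c-p-2\geq 2(k-p-1)+c.\]
So $K(O_\sigma,U_\sigma)$ is $(k-p-1)$-connected by induction. It lies in the links of both $\sigma$ and $\phi$, and Lemma \ref{carrier}(ii) proves the claim.

\emph{Step 3. The complex $L$ is $k$-connected.}

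Let $T\subset L\times A(U)$ be the union of the products $\sigma\times\tau$ of simplices which are orthogonal to each other. Over a $p$-simplex $\sigma$ of $L$ lies the complex $A(U\cap\sigma^\perp)$, which is $(k-p-1)$-connected by Theorem \ref{algebra}. Thus $T\to L$ is $k$-connected by Lemma \ref{carrier}(i). It remains to show that this map factors through a $k$-connected space.

Over a $q$-simplex $\tau$ of $A(U)$ lies the complex $L_\tau=K(O,U\cap\tau^\perp)$, and $r(U\cap\tau^\perp)\geq 2k+c-q-1$. By induction, $L_\tau$ is $(k-q)$-connected if $q\geq1$, and $L_v$ is $(k-1)$-connected for a vertex $v$. The $k$-skeleton of $L_v$ is therefore homotopy equivalent to a wedge of $k$-spheres, so it is null-homotopic in $L$ by Step 2.

Form $L^+$ by attaching to $L$ a cone on this $k$-skeleton for every vertex $v$. Then $L$ is a retract of $L^+$. Let $L_v^+$ be the union of $L_v$ with its cone; this is $k$-connected. Put $L^+_\tau=L_\tau$ for $\dim\tau\geq1$, and let $T^+=\bigcup_\tau L^+_\tau\times\tau$. By Lemma \ref{carrier}(i), the projection $T^+\to A(U)$ is $(k+1)$-connected. Since $A(U)$ is $k$-connected by Theorem \ref{algebra}, so is $T^+$. The required factorization is $T\subset T^+\to L^+\to L$.
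\end{proof}

\begin{remark}
In Step 2 we never make $\phi$ disjoint from the vertices of $Z$, and the finger moves even increase the number of intersections. The open sets $O_\sigma$ can have large second homology, with a degenerate intersection form. This is harmless, because all the algebra takes place in the fixed module $Q(M)$.
\end{remark}

\section{A Stability Theorem for Topological 4-Manifold Bundles}

\subsection{A resolution of the moduli space}
The arguments of this subsection are independent of the dimension. They follow \cite[Sections 5 and 6]{GRW1} and their topological version in \cite{Ku}.

Fix a non-empty closed $3$-manifold $P$ and a chart $\RR^3\subset P$. Let
\[\M(P)=\coprod_{[N]}B\Homeo_\partial(N),\]
where $N$ runs over the compact connected $4$-manifolds with boundary $P$, up to homeomorphism relative to $P$. Here $\Homeo_\partial(N)$ is the group of homeomorphisms fixing the boundary pointwise, with the compact-open topology. For a closed oriented simply connected $4$-manifold $Y$, gluing on the cobordism $(P\times[0,1])\# Y$, with the sum formed over the chart, defines a map
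\[s_Y\colon\M(P)\to\M(P).\]
Homeomorphic cobordisms give homotopic maps, so $s_Ys_{Y'}\simeq s_{Y\#Y'}\simeq s_{Y'}s_Y$.

Let $\widehat N$ be the union of $N$ with an external collar, which contains the boundary chart $\chi$. The vertices of a simplex of $K(\widehat N)$ are ordered by the positions $t_0<\dots<t_p$ of their feet. Let $S_p(\widehat N)$ be the space of $p$-simplices, where the parameters $t$ and $\epsilon$ have the usual topology and the embeddings have the compact-open topology. This defines a semi-simplicial space with an action of $\Homeo_\partial(N)$. Its underlying semi-simplicial set $S^\delta_\bullet(\widehat N)$ has realization $K(\widehat N)$.

\begin{proposition}\label{topologized}
In setting \textup{(H)} or \textup{(D)}, the realization $\|S_\bullet(\widehat N)\|$ is $k$-connected if $r(N)\geq2k+c$.
\end{proposition}
\begin{proof}
Let $B_{p,q}\subset S_p\times S^\delta_q$ be the open subspace of pairs $(\sigma,\tau)$ whose concatenation is an ordered $(p+q+1)$-simplex. The fiber of $\|B_{p,\bullet}\|\to S_p$ over $\sigma$ is $K(O,\sigma^\perp)$, where $O$ is obtained from $\widehat N$ by removing $C_\sigma$ and the boundary segment $\chi([0,t_p]e_1)$. By Lemma \ref{complement} and Theorem \ref{connectivity}, this fiber is $(k-p-1)$-connected.

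For a degreewise open semi-simplicial subspace of the product of a Hausdorff space with a semi-simplicial set, the projection from the realization to the space is $(n+1)$-connected if its fibers are $n$-connected \cite[Corollary 2.9]{GRW1}. So $\|B_{p,\bullet}\|\to S_p$ is $(k-p)$-connected, and $\|B_{\bullet,\bullet}\|\to\|S_\bullet\|$ is $k$-connected. Straight lines in the concatenated simplices give a homotopy from this map to the composite
\[\|B_{\bullet,\bullet}\|\to\|S^\delta_\bullet\|\to\|S_\bullet\|.\]
The middle space is $K(\widehat N,Q(N))$, which is $k$-connected by Theorem \ref{connectivity}.
\end{proof}

Passing to homotopy orbits, we obtain a semi-simplicial space
\[R_p=\coprod_{[N]}S_p(\widehat N)\hq\Homeo_\partial(N),\]
augmented over $R_{-1}=\M(P)$. Let $E_n$ be the connected sum of $P\times[0,1]$ with $n$ copies of $X$, placed side by side below the interval $J$. The copies of $X$ in $E_{p+1}$, together with vertical arcs, form a standard $p$-simplex $\sigma_p$. The rule $N\mapsto(N\cup E_{p+1},\sigma_p)$ defines a map $\alpha_p\colon\M(P)\to R_p$. We put $\alpha_{-1}=\mathrm{id}$.

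\begin{proposition}\label{resolution}
The maps $\alpha_p$ are weak equivalences, and $d_i\alpha_p\simeq\alpha_{p-1}s_X$ for $0\leq i\leq p$.
\end{proposition}
\begin{proof}
Let $E$ be obtained from $E_{p+1}$ by adding the external collar and deleting the inner boundary. By the parametrized isotopy extension theorem \cite{EK}, \cite[Theorem 6.5]{Si}, which holds in all dimensions, the homotopy fiber over $N$ of the map which glues on $E_{p+1}$ is the space $\mathcal E$ of open embeddings $E\to\widehat N$ that are the identity on the collar. For the first claim, we must show that $\mathcal E\to S_p(\widehat N)$, $j\mapsto j\circ\sigma_p$, is a weak equivalence.

This map lands in the subspace $S'_p$ of simplices with the same feet as $\sigma_p$. The inclusion $S'_p\subset S_p(\widehat N)$ is a weak equivalence: in a compact family, after decreasing the parameters $\epsilon$, we can move the feet linearly to their standard positions by isotopies of the collar which are translations near the feet.

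Let $D\subset E$ be the union of the outer boundary with the cores of $\sigma_p$. Let $\mathcal G$ be the simplicial set of germs along $D$ of families of open embeddings into $\widehat N$ which are the identity near the outer boundary. Equivalently, a simplex of $\mathcal G$ is a family of $p+1$ germs of summands along $C$, with disjoint cores and standard feet. The singular complexes of $\mathcal E$ and $S_p'$ map compatibly to $\mathcal G$. Both maps are weak equivalences, because collars can be rescaled, and $E$ and $H$ can be isotoped into any neighborhood of $D$ and of $C$, respectively, keeping a smaller neighborhood fixed. This proves the first claim.

For the second claim, slide the $i$-th copy of $X$ in $E_{p+1}$ towards the inner boundary, and then move all the copies horizontally to their standard positions. This gives a homeomorphism $E_{p+1}\cong E_1\cup E_p$ relative to the boundary. It takes $d_i\sigma_p$ to a simplex which is joined to $\sigma_{p-1}$ by moving the feet along $J$. Both the homeomorphism and this path are supported outside $N$, so they commute with $\Homeo_\partial(N)$ and give the required homotopy.
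\end{proof}

\subsection{The stability theorem}
We can now prove our main result. Recall that $c=4$ for simply connected manifolds, and that in setting (H) the number $r(M)$ is at least the number of orthogonal hyperbolic planes in $\pi_2(M)$.

\begin{theorem}\label{main_thm}
Let $M$ be a compact connected topological $4$-manifold with non-empty boundary. Suppose that either
\begin{itemize}
\item[(H)] $X=S^2\times S^2$ and $\pi_1(M)$ is virtually polycyclic, or
\item[(D)] $X=\CP^2$, and $M$ is simply connected and positive definite.
\end{itemize}
Then the stabilization map
\[H_k\big(B\Homeo_\partial(M);\ZZ\big)\longrightarrow H_k\big(B\Homeo_\partial(M\# X);\ZZ\big)\]
is an isomorphism for $2k\leq r(M)-c+1$ and an epimorphism for $2k\leq r(M)-c+3$.
\end{theorem}
\begin{proof}
Let $P=\partial M$. For $n\in\ZZ$, let $\M_n\subset\M(P)$ be the union of the components of those $N$ with $r(N)=n$ which become homeomorphic to $M$, relative to $P$, after adding copies of $X$ to both. We show by induction on $k$ that
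\begin{equation}\label{claim}
(s_X)_*\colon H_k(\M_{n-1})\to H_k(\M_n)
\end{equation}
is surjective for $2k\leq n-c+2$ and injective for $2k\leq n-c$.

Restrict $R_\bullet$ to $\M_n$. By Proposition \ref{resolution} and \eqref{rank}, the spectral sequence of this augmented semi-simplicial space has
\[E^1_{p,q}=H_q(\M_{n-p-1}),\qquad p\geq-1,\]
and the differential $d^1$ on this group is $(s_X)_*$ for even $p$ and zero for odd $p$. The cokernel and kernel of \eqref{claim} are $E^2_{-1,k}$ and $E^2_{0,k}$. By Proposition \ref{topologized}, we have $E^\infty_{p,q}=0$ for $2(p+q)\leq n-c$. So in the stated ranges these two groups vanish at $E^\infty$, and it is enough to see that no higher differential hits them.

Such a differential starts at a position $(p,q)$ with $q<k$. In the first case $p+q=k$ and $p\geq1$, and in the second case $p+q=k+1$ and $p\geq2$. In both cases
\[2q\leq n-c+2-2p.\]
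If $p$ is odd, then $E^2_{p,q}$ is the cokernel of $H_q(\M_{n-p-2})\to H_q(\M_{n-p-1})$. It vanishes by induction, because $2q\leq(n-p-1)-c+2$. If $p$ is even, then $E^2_{p,q}$ is the kernel of $H_q(\M_{n-p-1})\to H_q(\M_{n-p})$. It vanishes by induction, because $2q\leq(n-p)-c$. This proves the claim about \eqref{claim}.

Taking $k=0$, we see that $s_X$ is injective on $\pi_0(\M_n)$ for $n\geq c-1$. Any two components of $\M_n$ are identified by some power of $s_X$, so $\M_n$ is connected for $n\geq c-1$. The theorem is trivial for $k=0$. For $k\geq1$ its hypotheses imply $r(M)\geq c-1$, and so the map in question is \eqref{claim} for $n=r(M)+1$.
\end{proof}

\subsection{Other summands and characteristic classes}
Write $u=s_{S^2\times S^2}$. Let $\M^{\odd}\subset\M(P)$ be the union of the components of the simply connected manifolds whose intersection form is odd. We first apply the method of Section 2 in the limit of infinitely many stabilizations, where no algebraic input is needed.

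\begin{proposition}\label{blowup}
The map $s_{\CP^2}$ induces an automorphism of $H_*(\M^{\odd})[u^{-1}]$.
\end{proposition}
\begin{proof}
We take $X=\CP^2$. Let $N$ be simply connected and odd. We model $u$ by boundary connected sum along a disc which is disjoint from the chart $\chi$, and we let $N^\infty$ be the union of all the iterated stabilizations of $\widehat N$. Call an open subset $O\subset N^\infty$ \emph{odd} if it is admissible, has compact complement, and carries a class of odd square. Let $K'(O)\subset K(N^\infty)$ be the subcomplex of simplices $\sigma$ with cores in $O$ such that $O\setminus C_\sigma$ is again odd. We claim that $K'(O)$ is $k$-connected for all odd $O$, and argue by induction on $k\geq-1$.

Let $Z\subset K'(O)$ be a finite subcomplex of dimension at most $k$. The link of a vertex $\psi$ is $K'(O\setminus C_\psi)$, and being a simplex is an open condition. So Step 1 in the proof of Theorem \ref{connectivity} applies, and we may assume that the vertices of $Z$ are in general position. For each simplex $\sigma$ of $Z$, and also for $\sigma=\varnothing$, choose a cycle $y_\sigma$ in $O\setminus C_\sigma$ of odd square. Choose one of the added copies of $S^2\times S^2$ which lies in $O$ and misses all these cycles and cores, and let $e,f$ be its standard classes. Put
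\[v=y_\varnothing+e+\tfrac12\big(1-\lambda(y_\varnothing,y_\varnothing)\big)f.\]
Then $\lambda(v,v)=\lambda(v,f)=1$. By Theorem \ref{freedman}(ii) and Lemma \ref{general_position}, $v$ is the class of a summand $\phi$ with core in $O$ which is in general position with the vertices of $Z$. The spheres of a simplex $\sigma$ are orthonormal and orthogonal to $f$, so $\lambda_{C_\phi\cup C_\sigma}$ is surjective. By Proposition \ref{finger} and Lemma \ref{complement}, we may assume that each $O_\sigma=O\setminus(C_\phi\cup C_\sigma)$ is admissible and carries the class $y_\sigma-\lambda(y_\sigma,v)f$. This class has odd square, so $O_\sigma$ is odd. For $\sigma=\varnothing$ this says that $\phi$ is a vertex of $K'(O)$, which settles the case $k=-1$. For $k\geq 0$, the complexes $K'(O_\sigma)$ are $(k-1)$-connected by induction, and $Z$ is null-homotopic by Lemma \ref{carrier}(ii). This proves the claim.

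Let $S^{\odd}_\bullet\subset S_\bullet$ consist of the simplices whose complement has an odd intersection form. By the claim, the proof of Proposition \ref{topologized} shows that $\|S^{\odd}_\bullet(N^\infty)\|$ is weakly contractible. This space is the homotopy colimit of the corresponding spaces for the finite stabilizations of $\widehat N$, since compact families of summands can be shrunk towards their cores.

Now form the homotopy orbits $R^{\odd}_\bullet\to\M^{\odd}$ and pass to the mapping telescope along $u$. By Proposition \ref{resolution}, we obtain a spectral sequence with
\[E^1_{p,q}=H_q(\M^{\odd})[u^{-1}],\qquad p\geq-1,\]
in which $d^1$ is alternately $(s_{\CP^2})_*$ and zero. It converges to zero. If $(s_{\CP^2})_*$ is bijective in degrees less than $q$, then the rows below $q$ vanish at $E^2$. Hence $E^2_{-1,q}$ and $E^2_{0,q}$ vanish, and $(s_{\CP^2})_*$ is bijective in degree $q$ as well.
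\end{proof}

\begin{theorem}\label{other_summands}
Let $M$ be as in case \textup{(H)} of Theorem \ref{main_thm}, and let $Y$ be a closed oriented simply connected topological $4$-manifold. Suppose that $Y$ is even, or that $M$ is simply connected and odd. Then
\[H_k\big(B\Homeo_\partial(M);\ZZ\big)\longrightarrow H_k\big(B\Homeo_\partial(M\# Y);\ZZ\big)\]
is an isomorphism for $2k\leq r(M)-c+1$.
\end{theorem}
\begin{proof}
We have $r(M\#Y)\geq r(M)$. So by Theorem \ref{main_thm}, both groups agree with the homology of the corresponding components of the mapping telescope of $u$. It therefore suffices to show that $s_Y$ acts invertibly on $H_*(\M(P))[u^{-1}]$ in the first case, and on $H_*(\M^{\odd})[u^{-1}]$ in the second.

Let $b=b_2(Y)$, and let $\overline Y$ be $Y$ with the opposite orientation. The sum $Y\#\overline Y$ has vanishing signature and Kirby--Siebenmann invariant. By Freedman's classification \cite{F}, \cite[Theorem 10.1]{FQ}, we have
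\[\CP^2\#Y\#\overline Y\cong\CP^2\#b(S^2\times S^2),\]
and $Y\#\overline Y\cong b(S^2\times S^2)$ if $Y$ is even. So $s_Ys_{\overline Y}\simeq u^b$ in the first case. In the second case, $s_{\CP^2}s_Ys_{\overline Y}\simeq s_{\CP^2}u^b$ and Proposition \ref{blowup} applies.
\end{proof}

For a closed $4$-manifold $Y$, we write $\Homeo(Y,D^4)=\Homeo_\partial(Y\setminus\mathring D^4)$. Suppose that $Y$ is simply connected, and put $m(Y)=\min(b^+(Y),b^-(Y))$. By the classification of indefinite unimodular forms, the intersection form of $Y$ contains at least $m(Y)-1$ orthogonal hyperbolic planes.

\begin{corollary}\label{parity}
Let $Y$ and $Y'$ be closed oriented simply connected topological $4$-manifolds.
\begin{itemize}
\item[(i)] If $Y$ and $Y'$ are both even or both odd, and $2k\leq \min(m(Y),m(Y'))-4$, then $H_k(B\Homeo(Y,D^4))\cong H_k(B\Homeo(Y',D^4))$.
\item[(ii)] If $Y$ is indefinite or smoothable, then
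\[H_k\big(B\Homeo(Y^{\#n},D^4)\big)\to H_k\big(B\Homeo(Y^{\#(n+1)},D^4)\big)\]
is an isomorphism for $2k\leq n-4$.
\end{itemize}
\end{corollary}
\begin{proof}
For (i), compare both manifolds with $Y\#Y'$, using Theorem \ref{other_summands}. The same theorem gives (ii) for indefinite $Y$, since then $m(Y^{\#n})\geq n$. A definite smoothable $Y$ is homeomorphic, up to orientation, to a connected sum of copies of $\CP^2$ \cite{Do, F}. It is therefore covered by case (D) of Theorem \ref{main_thm}.
\end{proof}

Finally we return to the characteristic classes which come from cobordism categories. An oriented bundle of closed topological $4$-manifolds has rational Miller--Morita--Mumford classes $\kappa_{e^ap_1^b}$. They are the fiber integrals of the monomials in the Euler class and the first rational Pontryagin class of the vertical tangent microbundle.

\begin{corollary}\label{char_classes}
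Let $Y$ be a closed oriented simply connected topological $4$-manifold, and let $2k\leq m(Y)-4$.
\begin{itemize}
\item[(i)] The map $\QQ[\kappa_{e^ap_1^b} : a+b\geq2]\to H^*(B\Homeo(Y,D^4);\QQ)$ is injective in degree $k$.
\item[(ii)] Suppose that $Y$ is smooth. With any constant coefficients, every class in the image of
\[H^k\big(B\Homeo(Y,D^4)\big)\to H^k\big(B\Diff(Y,D^4)\big)\]
is pulled back from the loop space of the classifying space of the smooth $4$-dimensional cobordism category, with spin structures if $Y$ is even and with orientations if $Y$ is odd. With rational coefficients, this image consists exactly of the polynomials in the classes $\kappa_{e^ap_1^b}$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $Y$ be smooth. By \cite[Theorem 1.5]{GRW2}, which includes dimension four, the mapping telescope of the spaces $B\Diff(Y\#n(S^2\times S^2),D^4)$ has the homology of a component of the loop space in (ii). Its rational cohomology is the polynomial algebra in (i). By Theorem \ref{main_thm}, a class of degree $k$ on $B\Homeo(Y,D^4)$ extends uniquely to the corresponding telescope for homeomorphisms. Restricting this extension to the telescope for diffeomorphisms proves (ii), and also (i) for smooth $Y$. The isomorphisms of Corollary \ref{parity}(i) are induced by fiberwise connected sum with trivial bundles, so they preserve the classes $\kappa_{e^ap_1^b}$ of positive degree. This gives (i) in general.
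\end{proof}

Corollary \ref{parity}(ii) leaves out the definite manifolds which are not smoothable, such as the $E_8$-manifold. Our argument would need a two-dimensional core for such a summand on which to perform finger moves, and we do not have one. We expect that this is only a limitation of the method.

\begin{conjecture}\label{conjecture}
For every closed oriented simply connected topological $4$-manifold $Y$, the spaces $B\Homeo(Y^{\#n},D^4)$ satisfy homological stability as $n\to\infty$.
\end{conjecture}

\end{document}
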